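\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Non-integer Seifert fibred surgeries of large slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that no hyperbolic knot in $S^3$ has a non-integer Seifert fibred surgery. We show that for each $\eps>0$ there are at most finitely many counterexamples, over all genera $g$, whose slope satisfies $|p/q|\geq(2+\eps)g$. Asymptotically this is the whole range in which $L$-space surgeries occur. We deduce that, with finitely many exceptions in total, every non-integer slope $p/q\geq(1+\eps)rs$ is characterizing for the torus knot $T_{r,s}$. This is false for $\eps=0$. The proofs apply sutured manifold theory to the complement of a random closed curve in the knot exterior.
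\end{abstract}
\maketitle

\section{Introduction}
Write $S^3_{p/q}(K)$ for the result of $p/q$-surgery on a knot $K\subseteq S^3$, with $p,q$ coprime and $q\geq1$. The slope $p/q$ is \emph{characterizing} for $K$ if no other knot has a $p/q$-surgery orientation-preservingly homeomorphic to $S^3_{p/q}(K)$. Extending work of Ni and Zhang \cite{NZ}, McCoy proved that a torus knot has only finitely many non-integer slopes which are not characterizing, and he proposed a complete list of them \cite{McC}. What stands in the way of confirming his list is the following well-known conjecture.

\begin{conj}\label{conj:SF}
If $K$ is hyperbolic and $q\geq2$, then $S^3_{p/q}(K)$ is not Seifert fibred.
\end{conj}

The conjecture is known for several classes of knots, such as alternating knots \cite{IM}. A counterexample would have $q\leq8$ \cite{LM}, and the surgered manifold would be atoroidal \cite{BZ}. If the knot were fibred, it would have $|p/q|\leq4g(K)$ \cite{Ni}. None of these restrictions limits the number of counterexamples. Our main result is a finiteness theorem in which the knot, its genus and the Seifert fibred space are all allowed to vary.

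\begin{thm}\label{thm:main}
For each $\eps>0$, only finitely many hyperbolic knots $K\subseteq S^3$ have a Seifert fibred surgery $S^3_{p/q}(K)$ with
\[q\geq2\quad\text{and}\quad |p/q|\geq(2+\eps)g(K).\]
\end{thm}

For comparison, an $L$-space surgery always has $|p/q|\geq2g(K)-1$ \cite{OSrat}. For torus knots we obtain the following.

\begin{thm}\label{thm:torus}
For each $\eps>0$, there are only finitely many triples $(r,s,p/q)$, with $s>r>1$, $q\geq2$ and $p/q\geq(1+\eps)rs$, such that $p/q$ is not characterizing for $T_{r,s}$.
\end{thm}

It was known that $p/q$ is characterizing for $T_{r,s}$ once it is at least $\frac{43}{4}(rs-r-s)$ \cite{McCsharp}, and Ni lowered this threshold to $2(r-1)(s-1)+4$ \cite{Ni}. For non-integer slopes, Theorem~\ref{thm:torus} gives the optimal asymptotic threshold. Indeed, if $r>2$, $r\equiv2\bmod3$ and $s=\frac{8r-1}{3}$, then the half-integer slope $rs+\frac{2r-1}{6}$ is not characterizing for $T_{r,s}$ \cite{McC}.

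Theorem~\ref{thm:main} is the case of a Seifert surface in a statement about arbitrary essential surfaces. Let $\Delta(\cdot,\cdot)$ denote the distance between slopes. Let $p/q$ be a non-integer slope and put $n=\lfloor p/q\rfloor$. We say that $p/q$ is \emph{$\eps$-remote} for $K$ if the exterior of $K$ contains a connected, orientable, essential surface $F$ whose boundary slope $\tau$ lies outside the open interval $(n,n+1)$ and satisfies
\begin{equation}\label{eq:remote}
|\partial F|\cdot\min\{\Delta(\tau,n),\Delta(\tau,n+1)\}\geq(1+\eps)|\chi(F)|.
\end{equation}
The meridian is allowed as $\tau$. For instance, if $K$ has an essential meridional planar surface with $b$ boundary components, then every non-integer slope is $\frac2b$-remote.

\begin{thm}\label{thm:remote}
For each $\eps>0$, only finitely many hyperbolic knots in $S^3$ have a Seifert fibred surgery of $\eps$-remote slope.
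\end{thm}

Most of the work goes into the following restriction on the geometry of such knots.

\begin{thm}\label{thm:geometry}
There is a constant $C$, and for each $0<\eps\leq1$ a constant $\ell(\eps)>0$, with the following property. If a hyperbolic knot $K$ has a Seifert fibred surgery of $\eps$-remote slope, then
\begin{enumerate}[(i)]
\item the volume $V$ of $S^3\setminus K$ satisfies $V/\log V\leq C/\eps$; and
\item $S^3\setminus K$ has at most one primitive closed geodesic shorter than $\ell(\eps)$.
\end{enumerate}
\end{thm}

Gabai's theorem on Dehn filling \cite{Gab2} requires a homologically non-trivial surface disjoint from the torus being filled, and a knot exterior has none. We create one by drilling out a link $L$. Gabai's hierarchy then singles out a slope $\sigma$ which must be close to the boundary slope of every singular surface, up to an error that counts the intersections of the surface with $L$. If either conclusion of Theorem~\ref{thm:geometry} fails, then $L$ can be chosen to make this error negligible, both for $F$ and for a singular planar surface coming from the Seifert fibration. No slope is close to both. Given Theorem~\ref{thm:geometry}, an infinite family of counterexamples would converge to a knot in a solid torus, where the work of Miyazaki and Motegi \cite{MM} and of Gordon and Luecke \cite{GL04} applies.

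The index used to follow a surface through a hierarchy is Scharlemann's \cite{Sch89}. Inequalities like Proposition~\ref{prop:sutured} appear for embedded surfaces in work of Lackenby \cite{Lac97} and Wu \cite{Wu}. The use of straightened singular surfaces to study exceptional fillings is taken from Agol \cite{Agol} and Lackenby \cite{Lac00}.

\begin{rem}
We do not prove Conjecture~\ref{conj:SF}. Theorem~\ref{thm:main} says nothing about slopes with $|p/q|<2g(K)$. The constants in Theorem~\ref{thm:geometry} are effective, but the finite sets in the other theorems come from a compactness argument and we do not determine them.
\end{rem}

\section{Singular surfaces and sutured manifolds}
Throughout, $M$ is the exterior of a hyperbolic knot $K\subseteq S^3$, and $T=\partial M$. The filling of $M$ along a slope $\alpha$ is written $M(\alpha)$. All surfaces are compact and orientable.

\subsection{Reduced surfaces}
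A \emph{reduced surface} is a map $f\colon(S,\partial S)\to(M,T)$, where $S$ is connected, $\partial S\neq\emptyset$ and $\chi(S)<0$, such that
\begin{itemize}
\item each component of $\partial S$ is non-zero in $H_1(T)$; and
\item no essential embedded arc of $S$ has image homotopic, relative to its endpoints, into $T$.
\end{itemize}
We usually omit $f$ from the notation. By the loop theorem, a connected essential embedded surface with boundary is reduced. For a slope $\sigma$ we put
\[\sigma\cdot\partial S=\sum_c|\sigma\cdot c|,\]
where $c$ runs over the components of $\partial S$ and $\sigma\cdot c$ is the algebraic intersection number on $T$.

A reduced surface can be straightened. Choose an ideal triangulation of the interior of $S$. Each edge lifts to an arc joining two different parabolic points of $\partial\Hy^3$. So after a proper homotopy, every triangle maps to a geodesic ideal triangle. The resulting surface has area $2\pi|\chi(S)|$. We recover a map to $M$ by removing a small cusp neighbourhood.

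The next lemma is a variant of the constructions in \cite{Agol,Lac00}.

\begin{lem}\label{lem:planar}
Suppose that $Y=M(\alpha)$ is a Seifert fibred rational homology sphere. Then there is a reduced surface $P$ such that, for every slope $\sigma$,
\[\sigma\cdot\partial P\geq\Delta(\sigma,\alpha)\,|\chi(P)|.\]
\end{lem}
\begin{proof}
Let $W\subseteq Y$ be the filling solid torus and let $k\in\pi_1(Y)$ be its core. We consider maps $(P,\partial P)\to(M,T)$ with $P$ connected and planar. Call a boundary component \emph{special} if its class in $H_1(T)/\langle\alpha\rangle\cong\Z$ is non-zero, and \emph{ordinary} otherwise. Ordinary components can be capped off in $W$. Call $P$ a \emph{witness} if either
\begin{enumerate}[(a)]
\item it has exactly one special component; or
\item it has exactly two, and an arc joining them is not homotopic in $Y$, relative to its endpoints, into $W$.
\end{enumerate}
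Condition (b) does not depend on the arc, since $P$ caps off to an annulus.

A witness of type (a) exists if and only if $k$ has finite order. Suppose instead that $k$ has infinite order. Then $\pi_1(Y)$ is infinite and not cyclic, and a regular fibre $h$ generates an infinite cyclic normal subgroup. There are $g\notin\langle k\rangle$ and $j\neq0$ with $gk^jg^{-1}=k^{\pm j}$. Indeed, if $h\notin\langle k\rangle$ we take $g=h$ and $j=2$, and if $h=k^j$ any $g\notin\langle k\rangle$ will do. This relation is realized by a singular annulus in $Y$. Making it transverse to the core of $W$ gives a witness of type (b).

Choose a witness $P$ with the fewest boundary components, of type (a) if $k$ has finite order and of type (b) otherwise. No boundary component is null-homotopic in $T$, as it could then be capped off. Since $\pi_1(T)$ is a malnormal subgroup of $\pi_1(M)$, the surface $P$ is neither a disc nor an annulus.

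Suppose that an essential embedded arc $a$ is homotopic into $T$. Homotope it into $T$ and cut $P$ along it. If $a$ joins different boundary components, then they are not both special, and we obtain a smaller witness of the same type. So $a$ has both ends on one component $c$. It cuts $P$ into surfaces $P_1$ and $P_2$, each with fewer boundary components than $P$, and their new boundary components satisfy $c_1+c_2=c$.

Suppose first that one side, say $P_1$, contains no special component of $\partial P\setminus c$. If $c_1$ is special, then $P_1$ is a smaller witness of type (a). If $c_1$ is ordinary, then $P_2$ is a smaller witness of the same type as $P$. Both are impossible.

Otherwise $P$ has type (b), $c$ is ordinary, and there is one special component on each side. As there are no witnesses of type (a), both $c_1$ and $c_2$ are special. An arc joining the special components of $P$ and crossing $a$ once is a concatenation of such arcs for $P_1$ and $P_2$. Thus one of $P_1,P_2$ is a witness, which is again impossible.

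So $P$ is reduced. If it has $t$ ordinary boundary components, then $|\chi(P)|\leq t$, and each of these components is a non-zero multiple of $\alpha$.
\end{proof}

\subsection{Gabai's hierarchy}
We refer to \cite{Gab1} for sutured manifolds. The following is the first step in the proof of \cite[Theorem~1.8]{Gab2}.

\begin{thm}[Gabai]\label{thm:gabai}
Let $X$ be a compact, orientable, irreducible 3-manifold bounded by incompressible tori, one of which is $T$. Suppose that
\begin{enumerate}[(i)]
\item some non-zero class in $H_2(X,\partial X)$ is represented by a surface disjoint from $T$; and
\item if $U\subseteq X$ is bounded by $T$ and a second connected surface $T'$, and both $H_1(T)$ and $H_1(T')$ inject into $H_1(U)$, then $U$ is a collar of $T$.
\end{enumerate}
Then there is a sequence of decompositions of taut sutured manifolds
\[(X,\partial X)=(X_0,\gamma_0)\overset{\Sigma_1}\rightsquigarrow(X_1,\gamma_1)\rightsquigarrow\dots\overset{\Sigma_m}\rightsquigarrow(X_m,\gamma_m),\]
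with every $\Sigma_j$ disjoint from $T$, such that the component of $X_m$ containing $T=T\times\{0\}$ is $T\times[0,1]$, and $T\times\{1\}$ carries a positive even number of parallel essential sutures.
\end{thm}

As in \cite{Sch89}, we shrink the annular sutures of $X_j$ to a collection of curves $s_j$, and we take $\partial\Sigma_{j+1}$ to be transverse to $s_j$. Thus $s_0=\emptyset$. Put $R_j=\partial X_j\setminus s_j$. We need only the following standard properties.
\begin{itemize}
\item The components of $R_j$ and of $\Sigma_{j+1}$ are $\pi_1$-injective in $X_j$.
\item A closed curve in $\partial X_j$ transverse to $s_j$ meets it an even number of times.
\item Cutting along $\Sigma_{j+1}$ produces two copies of each component of $\partial\Sigma_{j+1}\setminus s_j$. The curves $s_{j+1}$ consist of exactly one copy of each, together with what remains of $s_j$.
\end{itemize}

Call a link $L$ in the interior of $M$ \emph{good} if it is either a knot which is null-homologous but not null-homotopic in $M$, or a union of two disjoint simple closed geodesics.

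\begin{lem}\label{lem:good}
The exterior $X\subseteq M$ of a good link satisfies the hypotheses of Theorem~\ref{thm:gabai}.
\end{lem}
\begin{proof}
No component of $L$ lies in a ball, so $X$ is irreducible. It is not a solid torus, so its boundary is incompressible. If $L$ is a knot, then a Seifert surface for $L$ in $M$ gives (i). If $L$ has two components, then $H_1(\partial X\setminus T)\cong\Z^4$ cannot inject into $H_1(X)\cong\Z^3$, which again gives (i).

Let $U$ and $T'$ be as in (ii). The image of $H_1(\partial U)$ in $H_1(U)$ has half the rank of $H_1(\partial U)$, so $T'$ is a torus. It is incompressible in $U$. If it is incompressible in $M$, then it is parallel to $T$ and we are done. Otherwise the closure of $M\setminus U$ is a solid torus containing $L$, and each component of $L$ is homotopic to a non-zero power of its core. This is impossible for two different simple closed geodesics. If $L$ is a null-homologous knot, then the core is null-homologous too, because $H_1(M)\cong\Z$. A longitude on $T'$ then bounds in $U$, contrary to assumption.
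\end{proof}

\subsection{The inequality}
For a reduced surface $f\colon S\to M$ transverse to $L$, write $|S\cap L|$ for the number of points in $f^{-1}(L)$.

\begin{prop}\label{prop:sutured}
For each good link $L$ there is a slope $\sigma$ on $T$ such that every reduced surface $S$ transverse to $L$ satisfies
\[\sigma\cdot\partial S\leq|\chi(S)|+|S\cap L|.\]
\end{prop}
\begin{proof}
Apply Theorem~\ref{thm:gabai} to the exterior of $L$, and let $\sigma$ be the slope of the sutures on $T\times\{1\}$. Fix $S$. Consider maps $(G,\partial G)\to(X_j,\partial X_j)$, where $G$ may be disconnected and $\partial G$ is transverse to $s_j$. Call such a map \emph{admissible} if
\begin{enumerate}[(1)]
\item the components of $\partial G$ mapping to $T$ are precisely the curves $\partial S$;
\item no embedded arc of $G$ joining two different such components is homotopic in $M$, relative to its endpoints, into $T$; and
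\item no component of $G$ is a sphere or a \emph{bad disc}, meaning a disc which misses $s_j$.
\end{enumerate}
The index of $G$ is
\[I(G)=|\partial G\cap s_j|-2\chi(G).\]
Every component of an admissible surface has non-negative index. Removing from $S$ a small disc around each point of $f^{-1}(L)$ gives an admissible surface in $X_0$ of index $2|\chi(S)|+2|S\cap L|$.

\begin{claim}
If $X_j$ has an admissible surface of index at most $I_0$, then so does $X_{j+1}$.
\end{claim}
\begin{proof}[Proof of Claim]
Write $\Sigma=\Sigma_{j+1}$. Among admissible surfaces $G$ of index at most $I_0$ transverse to $\Sigma$, minimize first $|\partial G\cap\Sigma|$ and then the number of circles in the preimage of $\Sigma$. Cut $G$ along this preimage to obtain a surface $G'$ in $X_{j+1}$. Each arc that we cut raises the Euler characteristic by one, and each of its two endpoints contributes one new intersection with the sutures. So $I(G')=I(G)$. Conditions (1) and (2) persist and no spheres are created. It remains to show that $G'$ has no bad disc $D$.

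Such a disc is not a whole component of $G$. If $\partial D$ is a circle in the preimage of $\Sigma$, then it is null-homotopic in $\Sigma$. We can redefine the map on $D$ to have image in $\Sigma$ and push it off. This removes a circle, contradicting minimality.

So $D$ is a polygon whose sides lie alternately in $\partial G$ and in the preimage of $\Sigma$. At each corner, $\partial D$ crosses one of the copies of $\partial\Sigma\setminus s_j$ lying in $R_{j+1}$. Now $\partial D$ is null-homotopic in $R_{j+1}$. Make a null-homotopy transverse to these copies and consider an outermost arc in their preimage. This gives a side $b$ of $D$ which is homotopic, relative to its endpoints, to a path $e$ in one copy of $\partial\Sigma\setminus s_j$.

If $b\subseteq\partial G$, then $b$ is homotopic to $e$ within $R_j$, since $R_j$ is $\pi_1$-injective. Performing this homotopy and pushing across $\partial\Sigma$ lowers $|\partial G\cap\Sigma|$ by two without changing the index.

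If $b$ is in the preimage of $\Sigma$, then cut $G$ along $b$ and attach to each copy of $b$ a disc realizing the homotopy to $e$. Push the two copies of $e$ to opposite sides of $\partial\Sigma$. This lowers both $|\partial G\cap\Sigma|$ and the index by two, and it preserves (1) and (2). At most one bad disc is created, since two could only arise from a bad disc of $G$. If there is one, we discard it, which raises the index by two.

In either case we have contradicted minimality.
\end{proof}

We obtain an admissible surface $G$ in $X_m$ with $I(G)\leq2|\chi(S)|+2|S\cap L|$. Let $c$ be a component of $\partial S$ and let $G_c$ be the component of $G$ containing it. As $G_c$ maps to $T\times[0,1]$, condition (2) shows that $c$ is its only boundary component on $T$. The rest of $\partial G_c$ lies on $T\times\{1\}$ and is homologous to $-c\neq0$. Hence $\chi(G_c)\leq0$, and $\partial G_c$ meets the sutures at least $2|\sigma\cdot c|$ times. Summing over $c$ gives $I(G)\geq2\,\sigma\cdot\partial S$.
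\end{proof}

\section{Links with few intersections}
We now find good links for which the error term in Proposition~\ref{prop:sutured} is small. In this section we identify the interior of $M$ with $\Hy^3/\Gamma$, and we write $V$ for its volume. Recall that $V>2$ \cite{CM}.

\subsection{Short geodesics}

\begin{lem}\label{lem:short}
For each $\eta>0$ there is $\ell>0$ with the following property. If $L$ is a union of two different primitive closed geodesics of length less than $\ell$, then $L$ is good, and every reduced surface $S$ can be homotoped so that $|S\cap L|<\eta|\chi(S)|$.
\end{lem}
\begin{proof}
When $\ell$ is small, the geodesics are the cores of disjoint Margulis tubes of radius at least $r$, where $r\to\infty$ as $\ell\to0$ \cite{BM}. Straighten $S$ and consider one of the tubes. By the coarea formula there is $\rho\in[r-1,r]$ such that $S$ meets the torus of radius $\rho$ transversely, in curves of total length at most $2\pi|\chi(S)|$.

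Let $G$ be a component of the preimage of the tube $D^2\times S^1$ of radius $\rho$. The class of $\partial G$ on the boundary torus is $a$ times the meridian, for some $a\in\Z$. The torus is flat and its meridian has length $2\pi\sinh\rho$, so $\partial G$ has length at least $2\pi|a|\sinh\rho$. The projection $G\to D^2$ has degree $a$. Since $G$ is connected, this projection is homotopic relative to $\partial G$ to a map with exactly $|a|$ transverse zeros. Doing this for every $G$, in both tubes, gives
\[|S\cap L|\leq\frac{2|\chi(S)|}{\sinh(r-1)}.\qedhere\]
\end{proof}

\subsection{Random commutators}
Call a point of $M$ \emph{thick} if it lies on no essential loop of length less than $\delta$. We fix a universal $\delta>0$ for which the thick points make up at least $9/10$ of the volume. To see that this is possible, note that any isometry $g$ of $\Hy^3$ satisfies
\[\sinh\tfrac12d(y,gy)\leq e^{d(x,y)}\sinh\tfrac12d(x,gx).\]
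So for small $\delta$, the $2$-neighbourhood of each component of the $\delta$-thin part lies in the corresponding Margulis tube or cusp. Passing to this neighbourhood multiplies the volume by at least $e^4$.

\begin{lem}\label{lem:count}
There is a universal constant $C_1\geq1$ such that, if $\tilde x,\tilde y\in\Hy^3$ are lifts of thick points and $A\leq\Gamma$ is abelian, then for all $R>0$
\[\#\{g\in A: d(\tilde x,g\tilde y)\leq R\}\leq C_1e^R.\]
\end{lem}
\begin{proof}
The group $A$ preserves a nested family of convex sets, which are either horoballs or neighbourhoods of a geodesic. The count is symmetric in $\tilde x$ and $\tilde y$. So we may assume that $\tilde y$ lies on the boundary $E$ of one of these sets and that $\tilde x$ is not in its interior. Nearest point projection to a convex set does not increase distances. Hence the points $g\tilde y$ being counted lie within distance $R$ of the projection $x'\in E$ of $\tilde x$.

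Intrinsically, $E$ is a flat plane, a flat cylinder or a line. Its intrinsic distance satisfies $d_E\leq\pi\sinh(d/2)$. For a horosphere, $d_E=2\sinh(d/2)$. For a cylinder of radius $\rho$, the inequality follows from
\[\cosh d-1=\cosh^2\!\rho\,(\cosh z-1)+\sinh^2\!\rho\,(1-\cos\theta)\geq\frac{2}{\pi^2}\,d_E^2,\]
where $z$ and $\theta\in[-\pi,\pi]$ are the differences in the cylindrical coordinates. The points $g\tilde y$ are $\delta$-separated, so there are at most $(1+2\pi\sinh(R/2)/\delta)^2$ of them.
\end{proof}

\begin{prop}\label{prop:random}
There is a universal constant $C$ such that, given two straightened reduced surfaces $S_1$ and $S_2$, there is a good knot $L$ with
\[|S_i\cap L|\leq C\,\frac{\log V}{V}\,|\chi(S_i)|\quad\text{for }i=1,2.\]
\end{prop}
\begin{proof}
Put $R=\log(200\,C_1V)$. Since $R>2$, the volume $v(R)=\pi(\sinh2R-2R)$ of a ball of radius $R$ in $\Hy^3$ is at least $e^{2R}$. Let
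\[\Omega=\{(\tilde x,\tilde y)\in\Hy^3\times\Hy^3: d(\tilde x,\tilde y)\leq R\}/\Gamma\]
be the space of oriented geodesic segments in $M$ of length at most $R$. The product of the volume measures gives $\Omega$ total mass $Vv(R)$. The endpoint map $\Omega\to M\times M$ locally preserves measure. Let $m(x,y)$ be the size of its fibre over $(x,y)$.

Choose $a\in\Omega$ uniformly at random, and let $x$ and $y$ be its endpoints. Then choose $b$ and $c$ independently and uniformly from the $m(x,y)$ segments with these endpoints. Each of $a,b,c$ is uniformly distributed in $\Omega$, and each of $x,y$ is uniformly distributed in $M$.

We first bound the probability that the loops $g=b\bar a$ and $g'=c\bar a$ commute in $\pi_1(M,x)$. The probability that $x$ or $y$ is not thick is at most $2/10$. The probability that $m(x,y)\leq20C_1e^R$ is at most
\[\frac{20C_1e^R\,V^2}{Vv(R)}\leq20C_1Ve^{-R}=\frac1{10}.\]
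Suppose that neither of these events occurs. If $g$ and $g'$ commute, then either $g=1$ or $g'$ lies in the centralizer of $g\neq1$, which is abelian. By Lemma~\ref{lem:count}, this has conditional probability at most
\[\frac{1+C_1e^R}{m(x,y)}\leq\frac1{10}.\]
So $g$ and $g'$ commute with probability at most $4/10$.

Next we count intersections. The initial vector of a uniformly chosen segment is distributed according to Liouville measure, independently of the length of the segment. This measure is invariant under the geodesic flow. So by Crofton's formula, a random segment of length $t$ meets a surface of area $\mathcal A$ in $t\mathcal A/2V$ points on average. The expected number of intersections of $a$, $b$ and $c$ with $S_i$ is therefore at most $3\pi R|\chi(S_i)|/V$ in total. By Markov's inequality, the number exceeds $12\pi R|\chi(S_i)|/V$ with probability at most $1/4$. Almost surely, all the intersections are transverse and lie in the interiors of the segments and of the triangles.

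Since $\frac4{10}+\frac14+\frac14<1$, there is a choice of $a,b,c$ for which $[g,g']\neq1$ and both intersection bounds hold. The loop $b\bar ac\bar ba\bar c$ represents $[g,g']$ and runs over each segment twice. A small perturbation of it is a good knot $L$ with $|S_i\cap L|\leq24\pi R|\chi(S_i)|/V$. As $V>2$, the number $R$ is at most a universal multiple of $\log V$.
\end{proof}

\section{Proving Theorems~\ref{thm:main},~\ref{thm:remote} and~\ref{thm:geometry}}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
Let $\alpha=p/q$ be an $\eps$-remote slope with $M(\alpha)$ Seifert fibred, and let $n$, $F$ and $\tau$ be as in \eqref{eq:remote}. Since $q\geq2$, we have $p\neq0$, so Lemma~\ref{lem:planar} provides a surface $P$. We show that there is no good link $L$ for which, after homotopies of $P$ and $F$,
\begin{equation}\label{eq:sparse}
|P\cap L|<\eps|\chi(P)|\quad\text{and}\quad|F\cap L|<\eps|\chi(F)|.
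\end{equation}
Conclusion (i) then follows from Proposition~\ref{prop:random}, and conclusion (ii) from Lemma~\ref{lem:short}.

Suppose that $L$ satisfies \eqref{eq:sparse}, and let $\sigma$ be the slope given by Proposition~\ref{prop:sutured}. Applying that proposition to $P$ gives $\Delta(\sigma,\alpha)<1+\eps\leq2$. As $q\geq2$, it follows that $\sigma$ is not the meridian and that $|\sigma-p/q|\leq1/q$. Hence $\sigma\in[n,n+1]$. In terms of the meridian $\mu$ and longitude $\lambda$, we can therefore write
\[\sigma=u(n\mu+\lambda)+v((n+1)\mu+\lambda)\]
with $u,v$ non-negative integers, not both zero. Since $\tau\notin(n,n+1)$, the intersection numbers of $\tau$ with $n\mu+\lambda$ and $(n+1)\mu+\lambda$ do not have opposite signs. So \eqref{eq:remote} gives
\[\sigma\cdot\partial F=|\partial F|\bigl(u\Delta(\tau,n)+v\Delta(\tau,n+1)\bigr)\geq(1+\eps)|\chi(F)|.\]
This contradicts Proposition~\ref{prop:sutured} and \eqref{eq:sparse}.
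\end{proof}

To pass from Theorem~\ref{thm:geometry} to finiteness, we use the classification of non-integer exceptional surgeries on hyperbolic knots in a solid torus.

\begin{thm}[Scharlemann, Miyazaki--Motegi, Gordon--Luecke]\label{thm:solidtorus}
Let $N$ be a hyperbolic manifold with two boundary tori $T$ and $T'$. Let $\mu$ and $\alpha$ be slopes on $T$ with $\Delta(\mu,\alpha)\geq2$, such that $N(\mu)$ is a solid torus and $N(\alpha)$ is not hyperbolic. Then, for all but finitely many of the slopes $\beta$ on $T'$ with $N(\mu,\beta)\cong S^3$, the manifold $N(\alpha,\beta)$ contains an incompressible torus.
\end{thm}

Here is how this statement is assembled from the literature. The manifold $N(\alpha)$ is irreducible by \cite{Sch90}. It is not a solid torus by \cite[Theorem~2.4.4]{CGLS}, and it is not Seifert fibred by \cite[Theorem~1.2]{MM}. So it is toroidal. Gordon and Luecke classify the hyperbolic knots in a solid torus with a non-integer toroidal surgery in \cite[Appendix]{GL04}. They are those obtained from Eudave-Mu\~noz's construction \cite{EM} by drilling out a twisting circle. Thus all but finitely many $\beta$ give an Eudave-Mu\~noz knot, with $\alpha$ its toroidal slope.

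\begin{proof}[Proof of Theorem~\ref{thm:remote}]
We may assume that $\eps\leq1$. Suppose that infinitely many hyperbolic knots $K_i$ have Seifert fibred surgeries along $\eps$-remote slopes $\alpha_i$. Since knots are determined by their complements \cite{GL89}, we may assume that the exteriors $M_i$ are pairwise non-homeomorphic. Their volumes are bounded by Theorem~\ref{thm:geometry}(i).

By the theory of J\o rgensen and Thurston \cite[Chapter~E]{BP}, a subsequence converges geometrically to a finite volume hyperbolic manifold $N$. Moreover, each $M_i$ is obtained by filling a fixed non-empty set of cusps of $N$ along slopes tending to infinity, and the cores of the filling tori are geodesics whose lengths tend to zero. By Theorem~\ref{thm:geometry}(ii), exactly one cusp is filled. So $\partial N=T\cup T'$ and $M_i=N(\beta_i)$, for distinct slopes $\beta_i$ on $T'$.

By the 6-theorem \cite{Agol,Lac00}, both $\alpha_i$ and the meridian of $K_i$ have length at most 6 on any embedded horospherical torus in $M_i$. Such tori can be chosen to converge to one in $N$. After passing to a further subsequence, the meridian is therefore a fixed slope $\mu$ on $T$, and $\alpha_i$ is a fixed slope $\alpha$ with $\Delta(\mu,\alpha)\geq2$.

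The manifold $N(\mu)$ has infinitely many $S^3$ fillings, so it is a solid torus \cite{GL89}. The manifold $N(\alpha)$ has infinitely many Seifert fibred fillings, so it is not hyperbolic. By Theorem~\ref{thm:solidtorus}, $M_i(\alpha)$ contains an incompressible torus for large $i$. However, Boyer and Zhang showed that a toroidal Seifert fibred surgery on a hyperbolic knot in $S^3$ has integer slope \cite{BZ}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g=g(K)$, and let $F$ be a Seifert surface of genus $g$. It is essential, with one boundary component of slope $0$. The left hand side of \eqref{eq:remote} is
\[\lfloor|p/q|\rfloor>(2+\eps)g-1>(1+\tfrac\eps2)(2g-1).\]
So $p/q$ is $\frac\eps2$-remote and Theorem~\ref{thm:remote} applies.
\end{proof}

\section{Surgeries on torus knots}
To apply Theorem~\ref{thm:main}, we need to bound the genus of a knot that shares a surgery with $T_{r,s}$. We use Greene's changemaker theorem \cite{Gre}, which was extended to non-integer slopes by Gibbons \cite{Gib} and refined by McCoy \cite{McCsharp}. We state only the part that we need.

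\begin{thm}[Greene, Gibbons, McCoy]\label{thm:changemaker}
Let $p/q=[a_0,\dots,a_l]^->1$, where $l\geq1$ and all $a_i\geq2$. Suppose that $S^3_{p/q}(K)$ is an $L$-space which bounds a simply connected, sharp, negative-definite 4-manifold $Z$ with no class of square $-1$. Put $t=b_2(Z)-\sum_{i=1}^l(a_i-2)$. Then there are positive integers $\rho_1,\dots,\rho_t$ such that
\[\lfloor p/q\rfloor=\sum_{i=1}^t\rho_i^2\quad\text{and}\quad2g(K)=\sum_{i=1}^t\rho_i(\rho_i-1).\]
\end{thm}

\begin{lem}\label{lem:genus}
If $S^3_{p/q}(K)\cong S^3_{p/q}(T_{r,s})$ with $q\geq2$ and $p/q>rs+1$, then $2g(K)\leq rs+q$.
\end{lem}
\begin{proof}
Put $x=p/q-rs>1$. The manifold $S^3_{p/q}(T_{r,s})$ is an $L$-space. It is obtained by surgery on an unknot with coefficient $-1$ and on three of its meridians with coefficients $-r/r'$, $-s/s'$ and $x$ \cite{Mos}. Here $0<r'<r$, $0<s'<s$ and $r'/r+s'/s=1-1/rs$. A Rolfsen twist changes the coefficients $-1$ and $x$ to $-2$ and $-x/(x-1)$. Expanding the three fractions, we obtain a star-shaped plumbing $Z$ with all weights at most $-2$.

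Write the central weight as $(-1)+(-1)$. This expresses the quadratic form of $Z$ as the sum of two forms. One is supported on the centre and the first two legs, and the other on the centre and the third leg. Both are negative-definite, since $r'/r+s'/s<1$ and $(x-1)/x<1$. So a class with non-zero central coefficient has square at most $-2$. The same is true of a non-zero class supported on the legs. Thus $Z$ is negative-definite and has no class of square $-1$. It has only one bad vertex, so it is sharp \cite{OSplumb}.

For $x>2$ we have $\frac{x}{x-1}=2-\bigl(\frac{x-1}{x-2}\bigr)^{-1}$. By induction, the third leg has at least $\lfloor x\rfloor$ vertices. Also $\sum_{i\geq1}(a_i-2)\leq q$, because $q$ is the numerator of $[a_1,\dots,a_l]^-$. So $t\geq\lfloor x\rfloor-q$ in Theorem~\ref{thm:changemaker}, and
\[2g(K)=\lfloor p/q\rfloor-\sum_{i=1}^t\rho_i\leq\lfloor p/q\rfloor-\lfloor x\rfloor+q=rs+q.\qedhere\]
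\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Suppose that $S^3_{p/q}(K)\cong S^3_{p/q}(T_{r,s})$, where $K\neq T_{r,s}$, $q\geq2$ and $p/q\geq(1+\eps)rs$. It is enough to bound $p$ in terms of $\eps$. By \cite[Section~4]{McC}, the knot $K$ is not a torus knot. If it is a satellite, then it is the $(w,c)$-cable of a torus knot or hyperbolic knot $K'$, where $w\geq2$, $p=qwc\pm1$ and $S^3_{p/q}(K)\cong S^3_{p/(qw^2)}(K')$. This leaves three cases.

If $K$ is a cable of a torus knot, then the classification in \cite{McC} gives
\[q=\lfloor s/r\rfloor,\quad s=\frac{rq^3\pm1}{q^2-1}\quad\text{and}\quad p=\frac{r^2q^4-1}{q^2-1}.\]
These imply that $p/q-rs<r$. So $s<1/\eps$, and $p$ is bounded.

In the other two cases, a hyperbolic knot has a Seifert fibred surgery with denominator $q$ or $qw^2$. This denominator is at most 8 \cite{LM}. For large $p$ we then have $p/q>rs+1$, and Lemma~\ref{lem:genus} gives
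\begin{equation}\label{eq:genus}
2g(K)\leq\frac{p}{q(1+\eps)}+8.
\end{equation}

If $K$ is hyperbolic, then \eqref{eq:genus} shows that $p/q\geq(2+\eps)g(K)$ for large $p$. By Theorem~\ref{thm:main} there are finitely many possibilities for $K$. Each has finitely many exceptional slopes, so $p$ is bounded.

If $K$ is a cable of a hyperbolic knot $K'$, then $q=w=2$. Thus $p=4c\pm1$ and $2g(K)=4g(K')+c-1$. By \eqref{eq:genus},
\[4g(K')\leq\frac{(1-\eps)p}{4(1+\eps)}+10.\]
So $p/8\geq(2+2\eps)g(K')$ for large $p$. Applying Theorem~\ref{thm:main} to the Seifert fibred surgery $S^3_{p/8}(K')$ bounds $p$ in this case too.
\end{proof}

\end{document}
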